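# Rigidity of Convex Surfaces in Hyperbolic Ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a closed surface of genus at least two. We prove that a smooth metric of curvature $>-1$ and a point of Teichmüller space are the induced metric and the conformal structure at infinity of exactly one equivariant convex immersion into $\mathbf H^3$. We also prove the dual statement for the third fundamental form. As a consequence, smooth grafting is a homeomorphism in each variable. The proof is based on the Gauss–Codazzi equations. Their derivative gives closed 1-forms, a Lagrangian subspace and a definite quadratic form. The Lagrangian turns monotonically as the surface moves outward, which carries rigidity from negatively curved surfaces to all convex ones.

**Contents**

1. Introduction
2. The Derivative Gauss–Codazzi Equations
3. Two Integral Identities
4. The Space of Convex Surfaces in an End
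5. Local Rigidity
6. Degenerations of Convex Surfaces
7. Global Rigidity, an Application and an Open Problem

## §1. Introduction

A convex surface in hyperbolic space has an induced metric. It also has a conformal structure, pulled back from the sphere at infinity by the Gauss map. The Weyl problem in hyperbolic ends asks whether the two can be prescribed independently, and whether they determine the surface. It goes back to Labourie's work on the existence question [La2]; see also [Sc2]. We solve this problem and its dual for smooth closed surfaces.

### 1.1. *Convex surfaces and the main results*

Let $S$ be a closed oriented surface of genus $g\ge2$, with Teichmüller space $\mathcal T$. Spaces of smooth tensors carry the $C^\infty$ topology.

**Definition.** A *convex surface* is a metric $I$ on $S$ together with a positive definite $I$-self-adjoint endomorphism $B$ of $TS$ satisfying
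$$d^\nabla B=0,\qquad \det B=1+K_I. \tag{1.1}$$
We set
$$II=I(B\cdot,\cdot),\qquad III=I(B\cdot,B\cdot),\qquad \sigma=I((1+B)\cdot,(1+B)\cdot).$$
The *conformal structure at infinity* is $c=[\sigma]\in\mathcal T$.

By Bonnet's theorem, $(I,B)$ is the same as an equivariant locally strictly convex immersion $F:\tilde S\to\mathbf H^3$, up to isometry. Let $n$ be its outward normal. The Gauss map $G:\tilde S\to\mathbf{CP}^1$ sends a point to the endpoint of its normal ray. It is the developing map of a complex projective structure whose conformal class is $c$. No discreteness of the holonomy is assumed.

The closest known results concern grafting. Let $gr(m,\lambda)$ be the conformal structure at infinity of the pleated surface with hyperbolic metric $m$ and bending lamination $\lambda$.

There is a smooth version [BMS1]. Given $m$ and $m^*\in\mathcal T$, there is a unique positive $m$-self-adjoint Codazzi tensor $b$ of determinant one such that $m(b\cdot,b\cdot)$ represents $m^*$ ([La2], [Sn]). For $s>0$, the *smooth grafting* $sgr_s(m,m^*)$ is the conformal structure at infinity of the convex surface $(\cosh^2(s/2)\,m,\ \tanh(s/2)\,b)$.

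**Theorem 1.1.** (Scannell–Wolf, Dumas–Wolf, Bonsante–Mondello–Schlenker)

*(a) ([SW]) The map $gr(\cdot,\lambda):\mathcal T\to\mathcal T$ is a homeomorphism.*

*(b) ([DW]) The map $gr(m,\cdot):\mathcal{ML}\to\mathcal T$ is a homeomorphism.*

*(c) ([BMS2]) The maps $sgr_s(m,\cdot)$ and $sgr_s(\cdot,m^*)$ are proper and surjective.*

To our knowledge, uniqueness for smooth surfaces was open even in the constant curvature case (c).

Let $\mathcal E$ be the space of convex surfaces. Let $\mathcal M_+$ be the space of metrics on $S$ of curvature $>-1$. Let $\mathcal M_-$ be the space of metrics of curvature $<1$ whose contractible closed geodesics all have length $>2\pi$.

**Theorem 1.2.** *Let $c\in\mathcal T$.*

*(a) For each $h\in\mathcal M_+$ there is exactly one convex surface with $I=h$ and conformal structure at infinity $c$.*

*(b) For each $h\in\mathcal M_-$ there is exactly one convex surface with $III=h$ and conformal structure at infinity $c$.*

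*Moreover, $\Phi_+=(I,c):\mathcal E\to\mathcal M_+\times\mathcal T$ and $\Phi_-=(III,c):\mathcal E\to\mathcal M_-\times\mathcal T$ are homeomorphisms.*

The curvature of $h$ may change sign, and the conditions on $h$ are necessary.

**Corollary 1.3.** *The maps $sgr_s(m,\cdot)$ and $sgr_s(\cdot,m^*)$ are homeomorphisms of $\mathcal T$.*

### 1.2. *The method and related work*

Luo [Lu] treats the cosine law as a relation between metric and curvature, and differentiates it. A symmetry of the derivative produces a closed 1-form, hence an energy. A sign makes the Hessian of the energy definite, which gives rigidity. The image of the curvature map is then found by studying degenerations.

Our treatment of (1.1) resembles this scheme. An infinitesimal bending $b=\dot B$ gives a closed 1-form with values in $\mathfrak{sl}_2(\mathbf C)$. The classes of these forms fill a Lagrangian subspace $Z$, which plays the role of the graph of the Hessian. The sign is the inequality $\det b\le0$, familiar from Blaschke's proof of the rigidity of ovaloids.

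The deformations fixing $c$ form a second Lagrangian $Q$, and rigidity means $Z\cap Q=0$. When $K_I\le0$ this follows from an integration by parts, in the spirit of [SW] and [DW]. That argument fails if the curvature is positive somewhere. However, the same sign shows that the Hessian decreases strictly as the surface moves outward. A Maslov index count then reduces every convex surface to the negatively curved case.

For polyhedral surfaces in ends, the Lagrangian property appears in [Sc3]. Lam and Lutz [LL] treat the analogue of Theorem 1.2(a) for ideal polyhedral tori. The rigidity theorems of [Sc1] and [DS] concern a different problem, where a compact manifold fills the convex side of the surface.

### 1.3. *The main technical result*

**Theorem 1.4.** *At any convex surface, the solutions of the linearization of (1.1) with $\dot I=0$ form a space of dimension $6g-6$. The derivative of $c$ maps this space isomorphically onto $T_c\mathcal T$. The same holds for the solutions that fix $III$.*

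### 1.4. *Organization*

Sections 2 and 3 contain the infinitesimal calculations. In §4 we join nested surfaces by monotone families. Theorem 1.4 is proved in §5, compactness in §6, and Theorem 1.2 in §7. Theorem 1.1 is not used.

## §2. The Derivative Gauss–Codazzi Equations

### 2.1. *Moving frames*

Let $e_1,e_2$ be a local oriented $I$-orthonormal frame, with complex coframe $\theta=\theta^1+i\theta^2$. Put
$$\eta=\theta\circ B,\qquad \alpha=\theta+\eta,\qquad \beta=\theta-\eta .$$
These are 1-forms with values in the Hermitian line bundle $L=(TS,I)$. We have $III=|\eta|^2$, $\sigma=|\alpha|^2$ and $4II=|\alpha|^2-|\beta|^2$.

Use the upper half-space model with base point $o=(0,1)$, and arrange that $G$ preserves orientation. Let $\Gamma\in PSL_2(\mathbf C)$ carry $o$, the two horizontal coordinate vectors and the downward unit vector to $F$, $dF(e_1)$, $dF(e_2)$ and $n$. Then $G=\Gamma(0)$ and
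$$\Gamma^{-1}d\Gamma=\frac12\begin{pmatrix} i\omega&\alpha\\ \bar\beta&-i\omega\end{pmatrix},\tag{2.1}$$
where $D=d+i\omega$ is the Levi-Civita connection. The self-adjointness of $B$ and equations (1.1) are equivalent to the flatness of (2.1), that is,
$$D\alpha=D\beta=0,\qquad i\,d\omega=-\tfrac12\alpha\wedge\bar\beta .\tag{2.2}$$
Here $i\,d\omega=\frac12K_I\,\theta\wedge\bar\theta$. The connection $D$ is torsion free for each of the coframes $\theta,\eta,\alpha$. Hence
$$K_I\,da_I=K_{III}\,da_{III}=K_\sigma\,da_\sigma .\tag{2.3}$$

To treat both parts of Theorem 1.2 together, regard $F$ and $n$ as maps to $\mathbf R^{3,1}$. For $\epsilon=1$ put $(h,A,X,X')=(I,B,F,n)$. For $\epsilon=-1$ put $(h,A,X,X')=(III,B^{-1},n,F)$. By (2.2), in either case a convex surface is the same as a metric $h$ with a positive $h$-self-adjoint tensor $A$ such that
$$d^{\nabla^h}A=0,\qquad \det A=1+\epsilon K_h. \tag{2.4}$$
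We have $II=h(A\cdot,\cdot)$, $\sigma=h((1+A)\cdot,(1+A)\cdot)$, and
$$dX'=dX\circ A,\qquad \nabla^2_hX=\epsilon\,(h\,X-II\,X').\tag{2.5}$$

### 2.2. *Surfaces with a given Gauss map*

We recall Epstein's description [Ep]. Fix a projective structure $P$, and write a conformal metric in a projective chart as $\sigma=\rho^{-2}|dz|^2$. There is a unique frame with $\Gamma(0)=z$ that satisfies (2.1) with $\alpha=dz/\rho$ and $\omega$ real, namely
$$\Gamma=\begin{pmatrix}1&z\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\rho_z/\rho&1\end{pmatrix}\begin{pmatrix}(2\rho)^{1/2}&0\\0&(2\rho)^{-1/2}\end{pmatrix}.\tag{2.6}$$
Computing $\beta$ gives $\beta=\alpha\circ B^*$, where
$$B^*=|\nabla\rho|^2-2\rho\,\mathrm{Hess}\,\rho \tag{2.7}$$
and the derivatives are Euclidean.

The map $F_\sigma=\Gamma(o)$ is a convex surface exactly when the eigenvalues of $B^*$ lie in $(-1,1)$. In that case $B^*=(1+B)^{-1}(1-B)$. Let $\mathcal U(P)$ be the set of such $\sigma$. In any holomorphic chart, with $q$ the Schwarzian derivative of the developing map, the condition reads
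$$|K_\sigma|+4\rho\,|\rho_{zz}+q\rho/2|<1.\tag{2.8}$$

Thus $\mathcal U(P)$ is the space of convex surfaces whose Gauss map develops $P$. Three facts follow from (2.6) and (2.7).

* The point $F_\sigma(z)$ lies on the horosphere at $z$ of Euclidean radius $\rho(z)$.
* A family $\sigma_t$ moves with normal speed $\nu=\frac12\partial_t\log\sigma_t$. We call it *increasing* if $\nu>0$ everywhere.
* The metric $e^{2t}\sigma$ gives the parallel surface at distance $t$, and replaces $B^*$ by $e^{-2t}B^*$.

### 2.3. *Closed 1-forms from infinitesimal bendings*

Let $E$ be the flat $\mathfrak{sl}_2(\mathbf C)$-bundle associated with the holonomy of $P$. In the frame $\Gamma$, write a section $\frac12\left(\begin{smallmatrix}f&u\\ v&-f\end{smallmatrix}\right)$ as $(u,f,v)\in L\oplus\mathbf C\oplus\bar L$. By (2.1), the flat connection is
$$\nabla(u,f,v)=\big(Du-f\alpha,\ \ df+\tfrac12(v\alpha-u\bar\beta),\ \ Dv+f\bar\beta\big).\tag{2.9}$$
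So an $E$-valued 1-form $(a_+,a_0,a_-)$ is closed if and only if
$$Da_+=\alpha\wedge a_0,\qquad 2\,da_0=\bar\beta\wedge a_+-\alpha\wedge a_-,\qquad Da_-=-\bar\beta\wedge a_0.\tag{2.10}$$

Differentiate (1.1) with $I$ fixed. Then $b=\dot B$ is self-adjoint, $\mathrm{tr}(B^{-1}b)=0$ and $d^\nabla b=0$. For $\tau=\theta\circ b=\dot\alpha$, the two algebraic conditions are
$$\mathrm{Re}(\theta\wedge\bar\tau)=0,\qquad \mathrm{Im}(\eta\wedge\bar\tau)=0.\tag{2.11}$$
They define a real plane bundle $\mathcal S$. A *bending* is a section $\tau$ of $\mathcal S$ with $D\tau=0$.

Conditions (2.11) are equivalent to $\alpha\wedge\bar\tau+\bar\beta\wedge\tau=0$. Hence every bending gives a closed form
$$a(\tau)=(\tau,0,-\bar\tau).$$
Since $B^{-1/2}bB^{-1/2}$ is symmetric and traceless,
$$\tfrac i2\,\tau\wedge\bar\tau=\det b\ da_I\le0,\quad\text{with equality only where }\tau=0.\tag{2.12}$$

If $III$ is fixed instead, we may take $\dot\eta=0$. Then $\dot\alpha=\dot\theta$ is $D$-closed and satisfies (2.11) with $\theta$ and $\eta$ exchanged. This says that $\dot\alpha=i\tau$ for a bending $\tau$. The two cases of Theorem 1.4 are therefore equivalent.

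**Lemma 2.1.** *The operator $D$ from sections of $\mathcal S$ to $L$-valued 2-forms is elliptic and surjective. Its kernel has dimension $6g-6$.*

**Proof.** The tensors $I(b\cdot,\cdot)$ in question are the symmetric tensors that are traceless for $II$. They are the real parts of quadratic differentials for the conformal structure of $II$. On these, the Codazzi operator of the metric $II$ is $\bar\partial$, and that of $I$ differs from it by terms of order zero. So $D$ is a real linear Cauchy–Riemann operator on a line bundle of degree $d=4g-4$. Such an operator has real index $2d+2-2g$, and it is onto when $d>2g-2$ ([MS], Theorem C.1.10). QED

### 2.4. *Two Lagrangian subspaces*

Identify $L$ with the tangent bundle of the Riemann surface $(S,\sigma)$ by $\alpha$, so that $D^{0,1}=\bar\partial$. If $(u,f,v)$ is parallel, then $u$ is a holomorphic vector field. Hence $u=0$, and (2.9) gives $f=v=0$.

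By Poincaré duality and the Euler characteristic, $H=H^1(S;E)$ therefore has complex dimension $6g-6$. It carries Goldman's complex symplectic form
$$\Omega([a],[a'])=\int_S a_0\wedge a_0'+\tfrac12(a_+\wedge a'_-+a_-\wedge a'_+).$$
Below, "Lagrangian" refers to the real symplectic form $\mathrm{Im}\,\Omega$.

Define $p:H\to H^{0,1}(S;L)=T_c\mathcal T$ by $p[a]=[a_+^{0,1}]$. This map evaluates a projective vector field at the Gauss point, so it depends only on $P$. The first variation of $c$ under a bending $\tau$ is $p[a(\tau)]$. Put
$$Q=\ker p,\qquad Z_\sigma=\{[a(\tau)]:\tau\text{ is a bending of }F_\sigma\}.$$

**Proposition 2.2.** *(a) Every class in $Q$ has a representative $(0,0,a_-)$, and $Q$ is Lagrangian.*

*(b) The map $\tau\mapsto[a(\tau)]$ is injective, and $Z_\sigma$ is Lagrangian.*

**Proof.** (a) Suppose $a_+^{0,1}=\bar\partial u$. Subtracting $\nabla(u,f,0)$ for a suitable $f$ makes $a_+=0$. Then $\alpha\wedge a_0=0$ by (2.10), and subtracting a suitable $\nabla(0,0,v)$ makes $a_0=0$. So $Q$ is isotropic. Its complex dimension is at least $(6g-6)-(3g-3)$, so it is Lagrangian.

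(b) Suppose $a(\tau)=\nabla(u,f,v)$, and let $y=u+\bar v$. Adding the first component of (2.9) to the conjugate of the third gives
$$Dy=f\alpha-\bar f\beta=2i(\mathrm{Im}f)\,\theta+2(\mathrm{Re}f)\,\eta.$$
By (2.11), $\mathrm{Im}\int Dy\wedge\bar\tau'=0$ for every section $\tau'$ of $\mathcal S$. Stokes' theorem and the surjectivity in Lemma 2.1 give $y=0$.

Rotation by $\pi/2$ and $B$ are linearly independent, so $f=0$. The middle component of (2.9) now reads $v\alpha=u\bar\beta$. Since $|v|=|u|$ and $|\beta|<|\alpha|$, we get $u=0$, and so $\tau=0$.

Thus $Z_\sigma$ has half the real dimension of $H$. It is isotropic because $\Omega([a(\tau)],[a(\tau')])=-\int\mathrm{Re}(\tau\wedge\bar\tau')$ is real. QED

Kernels of surjective elliptic operators vary continuously, and smoothly in smooth families. So the same is true of $Z_\sigma\subset H$ as $\sigma$ varies in $\mathcal U(P)$. Theorem 1.4 is now the statement that $Z_\sigma\cap Q=0$.

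## §3. Two Integral Identities

### 3.1. *Surfaces of non-positive curvature*

**Proposition 3.1.** *If $K_I\le0$, then $Z_\sigma\cap Q=0$.*

**Proof.** Suppose $[a(\tau)]\in Q$. By Proposition 2.2(a) there is a section $(u,f,v)$ with
$$\tau=Du-f\alpha,\qquad 2\,df=u\bar\beta-v\alpha.$$
Since $D\tau=0$, we have $\int Du\wedge\bar\tau=0$. Therefore
$$\int\tau\wedge\bar\tau=-\int f\alpha\wedge\bar\tau=\int|f|^2\alpha\wedge\bar\alpha-\int f\alpha\wedge D\bar u .$$
Apply Stokes' theorem to $f\bar u\alpha$ and use (2.2):
$$\int f\alpha\wedge D\bar u=\int\bar u\,df\wedge\alpha=\frac12\int|u|^2\bar\beta\wedge\alpha=\frac12\int K_I|u|^2\,\theta\wedge\bar\theta .$$
Multiplying by $i/2$, we obtain
$$\int\det b\ da_I=\int|f|^2da_\sigma-\frac12\int K_I|u|^2da_I.\tag{3.1}$$
The right side is non-negative, so $\tau=0$ by (2.12). QED

### 3.2. *Monotonicity*

The next identity has no curvature hypothesis.

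**Proposition 3.2.** *Let $\sigma_t$ be a smooth family in $\mathcal U(P)$ with normal speed $\nu$. Let $\tau_t$ be a smooth family of bendings, and $z_t=[a(\tau_t)]$. Then*
$$\mathrm{Im}\,\Omega(z,\dot z)=2\int_S\nu\,\det b\ da_I.\tag{3.2}$$
*For an increasing family this is negative whenever $z\neq0$.*

**Proof.** The class $z_t$ is represented on $\tilde S$ by the equivariant closed form $\mathrm{Ad}(\Gamma_t)a(\tau_t)$. So $\dot z$ is represented in the frame $\Gamma$ by $(\dot\tau,0,-\dot{\bar\tau})+[\xi,a(\tau)]$, where $\xi=\Gamma^{-1}\dot\Gamma$.

By (2.6), $\xi=(0,-\nu,*)$. Hence $[\xi,a(\tau)]=(-\nu\tau,*,-\nu\bar\tau)$. The middle entry does not pair with $a(\tau)$, so
$$\Omega(z,\dot z)=-\int\mathrm{Re}(\tau\wedge\dot{\bar\tau})-\int\nu\,\tau\wedge\bar\tau .$$
Take imaginary parts and use (2.12). QED

## §4. The Space of Convex Surfaces in an End

### 4.1. *An inner barrier*

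We use one existence theorem. It is Labourie's theorem on constant curvature surfaces, applied to the hyperbolic end of $P$.

**Theorem 4.1.** (Labourie [La1]) *For every projective structure $P$ on $S$ and every $\kappa\in(0,1)$, there is $\sigma^\kappa\in\mathcal U(P)$ with $\det B\equiv\kappa$.*

**Lemma 4.2.** *Let $\sigma_0,\sigma\in\mathcal U(P)$ satisfy $\max\det B_0<\min(1,\min\det B)$. Then $\sigma_0<\sigma$.*

**Proof.** Otherwise there is $t\ge0$ such that $\sigma_t=e^{2t}\sigma\ge\sigma_0$, with equality at some point. There the functions $\rho$ of the two metrics have the same 1-jet, and that of $\sigma_t$ has the smaller Hessian. By (2.7), the shape operator $B'$ of $\sigma_t$ satisfies $\det B'\le\det B_0$ at this point.

Passing to an outer parallel surface preserves $K_I\,da_I$ and increases $da_I$. So $\det B'\ge\min(1,\det B)$, a contradiction. QED

### 4.2. *Nested surfaces*

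For $\sigma_0\in\mathcal U(P)$, give $N=S\times[0,\infty)$ the hyperbolic metric with developing map $(x,r)\mapsto F_{e^{2r}\sigma_0}(x)$. The vertical lines are geodesics, and $r$ is the distance to $\partial N$. The principal curvatures of the levels lie between those of $\partial N$ and $1$. Hence
$$\mathrm{Hess}\,e^r\ \ge\ \min(1,\lambda_0)\,g_N,\tag{4.1}$$
where $\lambda_0$ is the least principal curvature of $\partial N$.

**Lemma 4.3.** *If $\sigma\in\mathcal U(P)$ and $\sigma>\sigma_0$, then $F_\sigma$ descends to the graph of a positive function in $N$, with upward normal. Its outer parallel surfaces foliate the region above the graph.*

**Proof.** Let $N'$ be the manifold built in the same way from $\sigma$. By (2.6), in the coordinates $(z,e^{-r})$ both developing maps extend to infinity as local diffeomorphisms, and they agree there. This gives an isometry $j$ between neighborhoods of infinity in $N'$ and $N$, equal to the identity at infinity.

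Extend $j$ down the vertical geodesics of $N'$, as a local isometry. This is possible until a level $j(S\times\{t\})$ first touches $\partial N$. At a touching point $j(x,t)$ the surfaces are tangent, so they share their normal ray, which ends at $x$. Then $e^{2t}\sigma(x)=\sigma_0(x)$, which is impossible for $t\ge0$. So $j$ is defined on all of $N'$, and $r\circ j>0$.

By convexity, a geodesic of $N'$ tangent to a level stays above that level for all time. Its image cannot be vertical, since it would then reach $\partial N$. So each $j(S\times\{t\})$ projects to $S$ by a local diffeomorphism homotopic to the identity, and is therefore a graph. The normal points upward for large $t$, hence for all $t$. Thus the graphs rise strictly with $t$. QED

**Lemma 4.4.** *Any $\sigma_0<\sigma$ in $\mathcal U(P)$ are joined by a smooth increasing path in $\mathcal U(P)$. For $\epsilon=\pm1$, there is a length non-increasing diffeomorphism $(S,h)\to(S,h_0)$ isotopic to the identity, where $h,h_0$ are the metrics attached to $\sigma,\sigma_0$ in §2.1.*

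**Proof.** Let $\Sigma\subset N$ be the graph given by $\sigma$, and $N_0$ the compact region below it. The function $\psi_0=e^r-1$ is strictly convex and vanishes on $\partial N$.

For small $a>0$, Lemma 4.3 applies to $e^{-2a}\sigma$. So the signed distance $\delta$ from $\Sigma$ is smooth on the collar $-a\le\delta\le0$, and $e^\delta-1$ is strictly convex there.

Let $\mu=(1-e^{-a})/2$, and choose $\lambda>0$ with $\lambda\psi_0<\mu$ on $N_0$. Then $\lambda\psi_0-\mu$ is larger than $e^\delta-1$ near $\delta=-a$ and smaller near $\Sigma$. Take a regularized maximum of the two on the collar, and extend it below by $\lambda\psi_0-\mu$. The result is a smooth strictly convex function $\psi_1$ on $N_0$, zero on $\Sigma$ and negative on $\partial N$. By convexity along vertical segments, $\psi_1<0$ off $\Sigma$.

For $s\in[0,1]$, the function $\psi_s=(1-s)\psi_0+s\psi_1$ has exactly one zero on each vertical segment, with positive derivative there. The zero sets are thus strictly convex graphs running from $\partial N$ to $\Sigma$. Their normal speed is $(\psi_0-\psi_1)/|\nabla\psi_s|>0$.

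Their Gauss maps $G_s$ are equivariant local diffeomorphisms with the same holonomy. The vector field $-(dG_s)^{-1}\partial_sG_s$ descends to $S$, and its flow reparametrizes the family so that $G_s=G_0$. This gives an increasing path in $\mathcal U(P)$. It ends at $\sigma$, because a conformal automorphism homotopic to the identity is trivial.

For the last assertion, reparametrize instead so that $\partial_sX$ is normal to the surface $X$. Then $\partial_sX=\nu X'$, and $\partial_sh=2\nu\,II>0$. QED

### 4.3. *A remark on topology*

**Lemma 4.5.** *Let $[0,\infty)$ act continuously on a space $\mathcal X$. Suppose $\mathcal U\subset\mathcal X$ is mapped into itself, and that each compact set is eventually moved into $\mathcal U$. If $\mathcal X$ is path connected, or simply connected, then so is $\mathcal U$.*

**Proof.** The action pushes a path or disc with boundary in $\mathcal U$ into $\mathcal U$, while the boundary stays in $\mathcal U$. QED

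Apply this to the scaling of metrics. It shows that $\mathcal U(P)$, $\mathcal M_+$ and $\mathcal M_-$ are simply connected. For $\mathcal M_-$ we use that a compact family of metrics has bounded curvature and a positive lower bound on the lengths of closed geodesics.

The lemma also shows that $\mathcal E$ is path connected. Indeed, the space of all pairs $(P,\sigma)$ is path connected: shrink the Schwarzian of $P$ to zero, move $\sigma$ to the hyperbolic metric, and use that the hyperbolic metrics form a path connected space.

## §5. Local Rigidity

### 5.1. *A proof of Theorem 1.4*

We recall the Maslov index from [RS]. For a smooth path $Z_t$ of Lagrangians, the *crossing form* on $Z_t\cap Q$ is $z\mapsto\mathrm{Im}\,\Omega(z,\dot z)$, for any extension $z_t\in Z_t$. If all crossing forms are non-degenerate, the crossings are isolated. The index is then the sum of their signatures, with weight $\frac12$ at the endpoints. It is additive under concatenation and invariant under homotopies with fixed endpoints.

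Let $\sigma\in\mathcal U(P)$. By Theorem 4.1 and Lemma 4.2 there is $\sigma_0<\sigma$ in $\mathcal U(P)$ with negative curvature. Choose $T>0$ so that $e^{2T}\sigma^{1-s}\sigma_0^s\in\mathcal U(P)$ for all $s\in[0,1]$. Then choose $T'>T$ with $e^{2T'}\sigma_0>e^{2T}\sigma$. We compare two paths from $\sigma_0$ to $e^{2T'}\sigma_0$.

The first is $e^{2t}\sigma_0$, $0\le t\le T'$. By (2.3) all these surfaces have negative curvature. By Proposition 3.1 there is no crossing, so the index is zero.

The second has three pieces:

1. the path from $\sigma_0$ to $\sigma$ given by Lemma 4.4;
2. the path $e^{2t}\sigma$, $0\le t\le T$;
3. the path $(e^{2T}\sigma)^{1-s}(e^{2T'}\sigma_0)^s$, $0\le s\le1$.

Each piece lies in $\mathcal U(P)$ and is increasing. By Proposition 3.2 all crossing forms are negative definite. So the index is at most $-\dim(Z_\sigma\cap Q)$.

Since $\mathcal U(P)$ is simply connected, the two indices are equal. Hence $Z_\sigma\cap Q=0$. QED

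**Remark 5.1.** Along an increasing path, write $Z_t=\{z+q_t(z):z\in Z_0\}$ with $q_t(z)\in Q$. The quadratic form $\mathrm{Im}\,\Omega(z,q_t(z))$ is the Hessian mentioned in §1.2. Its derivative is (3.2), so it is negative definite for $t>0$.

### 5.2. *The local homeomorphism*

We first check that $\Phi_-$ takes values in $\mathcal M_-$. This is known ([HR], [Sc1]), and we include the argument.

**Lemma 5.2.** *The third fundamental form of a convex surface lies in $\mathcal M_-$.*

**Proof.** The curvature is $<1$ by (2.4). Take a closed unit speed $III$-geodesic in $\tilde S$, of length $\ell$. By (2.5), $n''=-n+kF$ along it, with $k>0$. Let $e$ complete $F,n,n'$ to an orthonormal frame of $\mathbf R^{3,1}$. Then $F'=kn'+me$ and $e'=mF$ for some function $m$.

The map $(t,s)\mapsto\cosh s\,F+\sinh s\,e$ immerses an annulus in $\mathbf H^3$. Its normal is $n(t)$ and its metric is $k^2\cosh^2s\,dt^2+(ds+m\,dt)^2$. Essential loops of bounded length stay in a compact set, so a closed geodesic goes once around the annulus. It is transverse to the rulings, so $t$ is monotone along it. Its total curvature in $\mathbf H^3$ is at most $\int|dn|=\ell$. By the hyperbolic Fenchel theorem, a closed curve in $\mathbf H^3$ has total curvature $>2\pi$. QED

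The sets $\mathcal M_\pm$ are open. For $\mathcal M_-$ this holds because contractible closed geodesics of length $\le2\pi$ subconverge when the metrics converge.

**Proposition 5.3.** *The maps $\Phi_\pm$ are local homeomorphisms.*

**Proof.** A positive self-adjoint $A$ with $\det A=1+\epsilon K_h$ is determined by $h$ and the conformal structure $J$ of $h(A\cdot,\cdot)$. Consider the smooth map
$$(h,J)\mapsto\big(d^{\nabla^h}A,\ [h((1+A)\cdot,(1+A)\cdot)]\big)$$
from $C^{3,\gamma}\times C^{1,\gamma}$ to $C^{0,\gamma}\times\mathcal T$, where $0<\gamma<1$.

At a convex surface its derivative in $J$ is $\tau\mapsto(D\tau,[\tau^{0,1}])$ on sections of $\mathcal S$, multiplied by $i$ when $\epsilon=-1$. This is an isomorphism by Lemma 2.1 and Theorem 1.4. The implicit function theorem gives a locally unique solution $J(h,c)$ of (2.4). By elliptic regularity it is smooth when $h$ is, and it depends continuously on $(h,c)$ in the $C^\infty$ topology. QED

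## §6. Degenerations of Convex Surfaces

**Proposition 6.1.** *Let $(h_j,A_j)$ be solutions of (2.4) with $h_j\to h\in\mathcal M_\epsilon$ and $c_j\to c\in\mathcal T$. Then a subsequence of $A_j$ converges smoothly to a positive definite solution for $h$.*

The proof occupies this section. Let $P_j$ and $\sigma_j$ be the data at infinity. The constants $C$ do not depend on $j$.

### 6.1. *An area estimate*

The next lemma is a smooth form of Tanigawa's inequality [Ta]; compare [BMS2].

**Lemma 6.2.** *Let $(h,A)$ be a convex surface with $K_h<0$. If $f:(S,\sigma)\to(S,h)$ is smooth and homotopic to the identity, then*
$$\mathrm{Area}(\sigma)-2\pi\epsilon\chi(S)\le\Big(2\,\mathrm{Area}(\sigma)\int|df|^2da_\sigma\Big)^{1/2}.$$

**Proof.** Write $f=\exp Y$ for a vector field $Y$. Let $e_1,e_2$ be $h$-orthonormal eigenvectors of $1+A$, with eigenvalues $t_1,t_2$. Norms of Jacobi fields are convex, so $|df(e_i)|\ge1+h(\nabla_{e_i}Y,e_i)$.

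The cofactor of the Codazzi tensor $1+A$ is divergence free. So after weighting by $t_2,t_1$ and integrating, the terms in $Y$ vanish:
$$\int(t_1+t_2)\,da_h\le\int\big(|df(e_1/t_1)|+|df(e_2/t_2)|\big)\,da_\sigma .$$
The left side equals $\mathrm{Area}(\sigma)-2\pi\epsilon\chi(S)$, because $t_1t_2=t_1+t_2+\epsilon K_h$. Apply the Cauchy–Schwarz inequality on the right. QED

### 6.2. *The projective structures converge*

Choose smoothly converging hyperbolic metrics $m_j$ representing $c_j$. Let $\chi_j:(S,m_j)\to(S,\sigma_j)$ be conformal and isotopic to the identity. Then $\chi_j^{-1}:(S,\sigma_j)\to(S,h_j)$ has the same energy as the identity map $(S,m_j)\to(S,h_j)$, which is bounded.

Fix $0<\kappa<\min(1,\inf_j\min\det B_j)$, and take $\sigma_j^\kappa\in\mathcal U(P_j)$ from Theorem 4.1. Its first and third fundamental forms have negative curvature, and $\sigma_j^\kappa<\sigma_j$ by Lemma 4.2. Compose $\chi_j^{-1}$ with the map of Lemma 4.4 and apply Lemma 6.2 to $\sigma_j^\kappa$. This gives $\mathrm{Area}(\sigma_j^\kappa)\le C$.

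Until §6.5 we pull everything back by $\chi_j$. This does not affect the geometric bounds to be proved. Write $\sigma_j^\kappa=e^{2w_j}m_j$. Its curvature $K$ lies in $(-1,0)$ by (2.3) and (2.8), and
$$\Delta w_j=-1-Ke^{2w_j}.$$
The minimum principle gives $w_j\ge0$. The inequality $\Delta w_j\ge-1$ and the area bound give $w_j\le C$. So $\Delta w_j$ is bounded, and $w_j$ is bounded in $W^{2,4}$.

Now (2.8), in the Fuchsian charts of $m_j$, bounds the Schwarzians of $P_j$ in $L^2$. They are holomorphic, so $P_j$ converges to some $P$ along a subsequence.

Take $e^{2w}\lim m_j\in\mathcal U(P)$ with $\det B\equiv\kappa$, and put $\sigma_{0,j}=e^{2w}m_j$. For large $j$ this lies in $\mathcal U(P_j)$, and its principal curvatures converge uniformly. By Lemmas 4.2 and 4.3, $\sigma_{0,j}<\sigma_j$, and our surface is a graph $\Sigma_j$ in the manifold $N_j$ built on $\sigma_{0,j}$. The constant in (4.1) and the area of $\partial N_j$ are bounded below.

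### 6.3. *The heights are bounded*

We show that $r\le C$ on $\Sigma_j$.

For $\epsilon=1$, vertical projection gives $\mathrm{Area}(h_j)\ge\cosh^2(\min r)\,\mathrm{Area}(\partial N_j)$. Also, the oscillation of $r$ is at most the diameter of $h_j$. The bound follows.

Let $\epsilon=-1$, and suppose $\max r\to\infty$. At a highest point the normal is vertical, so $\sigma_j/\sigma_{0,j}=e^{2r}$ there. Take converging projective charts $\{|z|\le2\}$ centered at these points, and write $\sigma_j=\rho_j^{-2}|dz|^2$. Then $\rho_j\le C$ and $\rho_j(0)\to0$.

*A gradient bound.* By (2.7), $2\rho\rho''>\rho'^2-1$ along every unit speed line. So $(\rho'^2-1)/\rho$ increases as long as $\rho'>0$. Start at a point of $\{|z|\le1\}$ and move in the gradient direction. If this quantity starts at $M>0$, then $(\sqrt\rho)'\ge\sqrt M/2$ on a segment of length one, so $M\le4C$. Hence the $\rho_j$ are uniformly Lipschitz on $\{|z|\le1\}$.

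*Rescaling.* The $h_j$-area of $S$ is bounded. Split $\{\rho_j(0)<|z|<1\}$ into many annuli of large modulus and choose the one of least area. This gives $\lambda_j$ and $R_j\to\infty$ such that
$$\rho_j(0)\le\lambda_j/R_j,\qquad \lambda_jR_j\le1,$$
and the $h_j$-area of $\{\lambda_j/R_j<|z|<\lambda_jR_j\}$ tends to zero. By (2.3) and (2.4), the $I$-area and the total absolute curvature of this annulus also tend to zero.

In the chart $\zeta=z/\lambda_j$, the function $\rho_j$ becomes $\hat\rho_j(\zeta)=\rho_j(\lambda_j\zeta)/\lambda_j$. A subsequence converges locally uniformly on $\mathbf C$ to a function $\hat\rho$ with $0\le\hat\rho\le C|\zeta|$.

The curvature density $\Delta\log\hat\rho_j$ tends to zero in $L^1_{loc}(\mathbf C^*)$. Subtract its logarithmic potential on compact annuli and apply Harnack's theorem. It follows that either $\hat\rho\equiv0$, or $\log\hat\rho$ is harmonic on $\mathbf C^*$. In the second case $\log(C|\zeta|/\hat\rho)$ is non-negative and harmonic on $\mathbf C^*$, hence constant. In both cases $\hat\rho=a|\zeta|$ for some $a\ge0$.

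*The case $a<1$.* Fix $a'\in(a,1)$ and $R>2/(1-a')$. For large $j$ we have $\hat\rho_j\le a'|\zeta|$ on $\{1/R\le|\zeta|\le R\}$. The point $F(\zeta)$ lies on the horosphere of radius $\hat\rho_j$ at $\zeta$. So its height is at most $2R$, and its vertical projection to $\mathbf C$ is within $a'|\zeta|$ of $\zeta$.

By degree, the projection of this annulus covers $\{1<|w|<2\}$. Its $I$-area is therefore at least $3\pi/(4R^2)$, a contradiction.

*The case $a\ge1$.* Let $U_j=\{|\zeta|<1\}$. Since $h_j\le\sigma_j$, the $h_j$-length of $\partial U_j$ is at most $2\pi+o(1)$.

The total curvature of $\{|\zeta|<s\}$ is $2\pi s$ times the $s$-derivative of the mean of $\log\hat\rho_j$ over $|\zeta|=s$. For $1\le s\le2$ it differs from that of $U_j$ by $o(1)$. Integrating against $ds/s$ gives
$$\int_{U_j}K_{h_j}\,da_{h_j}\to2\pi.\tag{6.1}$$

Since $h\in\mathcal M_-$, there is $k\in(0,1)$ such that $K_h<k$ and all contractible closed geodesics are longer than $2\pi/\sqrt k$. A cocompact proper length space of curvature $\le k$ with no closed geodesic shorter than $2\pi/\sqrt k$ is $CAT(k)$ ([BH], II.4.16). This applies to $(\tilde S,h)$.

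Reshetnyak's theorem [Re] says that a closed curve of length $\ell<2\pi/\sqrt k$ in such a space is spanned by a 1-Lipschitz image of a convex domain of perimeter $\ell$ in the sphere of curvature $k$. Since $\tilde S$ is a plane, this image covers the disc $U$ bounded by the curve when the curve is simple. The spherical isoperimetric inequality then gives
$$k\,\mathrm{Area}(U)\le2\pi-\sqrt{4\pi^2-k\ell^2}.$$
Apply this to lifts of $\chi_j(U_j)$. The upper limit of the left side of (6.1) is at most $2\pi(1-\sqrt{1-k})$, a contradiction.

### 6.4. *The principal curvatures are bounded*

We use the maximum principle of Weyl and Pogorelov, with a convex barrier as in [GL]. Drop the index $j$. Let $\mu_1\ge\mu_2$ be the eigenvalues of $A$. Put $l=\log(1+\epsilon K_h)$, which is bounded in $C^2$. Write $T=II$ and $\mathcal L=\sum_i\mu_i^{-1}\nabla_i\nabla_i$, in an $h$-orthonormal eigenframe.

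By the Codazzi equation, $T_{ik;m}$ is totally symmetric. The Ricci identity and the second derivative of $\log\det A=l$ give
$$T_{11;22}=T_{22;11}+K_h(\mu_1-\mu_2),\qquad \sum_i\frac{T_{ii;11}}{\mu_i}=l_{11}+\sum_{i,k}\frac{T_{ik;1}^2}{\mu_i\mu_k}.$$
Extend $e_1$ from a given point by radial parallel transport. At that point,
$$\mathcal L\log T_{11}=\sum_i\frac{T_{11;ii}}{\mu_1\mu_i}-\sum_i\frac{T_{11;i}^2}{\mu_1^2\mu_i}\ \ge\ \frac{l_{11}}{\mu_1}-\frac{|K_h|}{\mu_2}\ \ge\ -C\mu_1.\tag{6.2}$$

By (2.5), the component of $\mathcal LF$ tangent to $\mathbf H^3$ is $-2n$ when $\epsilon=1$, and $-2n+dn(\nabla l)$ when $\epsilon=-1$. It is bounded in both cases.

The sum $\sum_i|dF(e_i)|^2/\mu_i$ equals $\mu_1^{-1}+\mu_2^{-1}$ or $\mu_1+\mu_2$ respectively. Both are comparable to $\mu_1$, since $\mu_1\mu_2=e^l$. So (4.1) and §6.3 give a uniform $c_0>0$ with
$$\mathcal L(e^r)\ge c_0\mu_1-C.\tag{6.3}$$

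Fix $M$ large. At a maximum of $\log\mu_1+Me^r$, the function $\log T_{11}+Me^r$ also has a local maximum. There (6.2) and (6.3) bound $\mu_1$. Since $r$ is bounded, $\mu_1\le C$ everywhere, and hence $\mu_2\ge1/C$.

### 6.5. *The end of the proof of Proposition 6.1*

Return to the original parametrization. Fix $x_0\in\tilde S$ and let $u=-\langle X,X'(x_0)\rangle$. By (2.5) and §6.4, $u$ is bounded in $C^2$ on a ball of uniform radius about $x_0$, and there
$$\nabla^2u-\epsilon uh=\big(1+u^2-\epsilon|\nabla u|^2\big)^{1/2}\,II,$$
with the square root lying in $[\frac12,2]$.

Taking determinants gives a uniformly elliptic Monge–Ampère equation for $u$, whose coefficients converge smoothly. The interior $C^{2,\gamma}$ estimate ([GT], Chapter 17) and Schauder theory bound all derivatives of $u$, and hence of $II$. So a subsequence of $A_j$ converges smoothly. The limit is positive definite by §6.4. QED

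## §7. Global Rigidity, an Application and an Open Problem

### 7.1. *A proof of Theorem 1.2*

By Propositions 5.3 and 6.1, $\Phi_\epsilon:\mathcal E\to\mathcal M_\epsilon\times\mathcal T$ is a proper local homeomorphism of metrizable spaces. It is therefore a covering map. By §4.3, $\mathcal E$ is path connected and the base is simply connected. The base is also locally path connected, and $\mathcal E$ is non-empty. Hence $\Phi_\epsilon$ is a homeomorphism. QED

### 7.2. *A proof of Corollary 1.3*

Fix $m$. The convex surfaces with $I=\cosh^2(s/2)\,m$ are those with $B=\tanh(s/2)\,b$, where $b$ is as in §1.1. They correspond bijectively to the points $m^*=[m(b\cdot,b\cdot)]$ of $\mathcal T$. By Theorem 1.2(a), $sgr_s(m,\cdot)$ is a bijection with continuous inverse. It is a homeomorphism by invariance of domain.

Now fix a hyperbolic metric $m^*$. The metric $\sinh^2(s/2)\,m^*$ has negative curvature, so it lies in $\mathcal M_-$. The same argument applies, using Theorem 1.2(b) and $A=\coth(s/2)\,b^{-1}$. QED

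### 7.3. *Singular metrics*

Smoothness is used in Lemma 2.1 and in §6. We have not proved the analogue of Theorem 1.2 for general Alexandrov metrics of curvature $\ge-1$. Such a theorem would contain both Theorem 1.2(a) and Theorem 1.1(b). Remark 5.1 may help, since it bounds the Hessian of a surface between those of any inner and outer surface, with no control on its principal curvatures.
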